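\documentclass[11pt]{amsart}
\usepackage[text={475pt,660pt},centering]{geometry}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\a}{\mathbf{a}}
\newcommand{\ab}{\bar{\mathbf{a}}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\C}{\mathscr{C}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\indc}{\mathbf{1}}
\newcommand{\err}{\mathrm{err}}
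\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Optimal estimates for Green's functions on percolation clusters]{Optimal homogenization of the parabolic and elliptic Green's functions on percolation clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rate of convergence and the stochastic integrability in the homogenization of the heat kernel and of the Green's function on the supercritical percolation cluster, in every dimension $d\ge2$. This settles a conjecture of Dario and Gu. The rates they predicted hold and cannot be improved, including the logarithmic factor in dimension two. The integrability they predicted is false: the optimal exponents are $2/(2d+1)$ for the heat kernel and $1/d$ for the Green's function, and both are attained. The proof uses a heat kernel bound which is sharp in the presence of traps, and a large-scale Lipschitz estimate whose minimal scale has an exponential tail.
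\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{General introduction and main results}

Let $d\ge2$ and $\lambda\in(0,1]$. We attach to the bonds of $\Zd$ i.i.d.\ conductances $\a(e)\in\{0\}\cup[\lambda,1]$, call a bond open if $\a(e)>0$, and assume that $\p:=\P[\a(e)>0]$ exceeds the percolation threshold. We write $\C$ for the infinite open cluster and $\theta:=\P[0\in\C]$. The variable speed random walk on $\C$ has generator
\[
\nabla\cdot\a\nabla u(x):=\sum_{z\sim x}\a(\{x,z\})(u(z)-u(x)),
\]
and $p(t,x,y)$ denotes its transition probability. The walk rescales to a Brownian motion of diffusivity $\bar\sigma^2>0$, with heat kernel
\[
\bar p(t,x):=(2\pi\bar\sigma^2t)^{-d/2}\exp\big(-|x|^2/(2\bar\sigma^2t)\big).
\]

A local limit theorem on the cluster is due to Barlow and Hambly~\cite{BH}. Dario and Gu~\cite{DG} made it quantitative: for each $\delta>0$, they bound $p-\theta^{-1}\bar p$ by $t^{-\frac d2-\frac12+\delta}$ times a Gaussian factor, after a random time having a stretched exponential moment of unspecified order. In~\cite[Section 1.4]{DG} they conjectured the optimal form of this estimate. To state it, we write $X\le\O_s(A)$ when $\E[\exp((X_+/A)^s)]\le2$, and set
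\[
\ell(r):=\log^{\frac12}(e+r)\quad\text{if }d=2,\qquad\qquad \ell(r):=1\quad\text{if }d\ge3 .
\]
The conjecture says that $t^\delta$ can be replaced by $\ell(t)$, in the sense of $\O_s$ for every $s<2(d-1)/d$, and that the same holds for the elliptic Green's function. Our first result gives the conjectured rate, with a different exponent.

\begin{theorem}\label{t.par}
There exists $C(d,\p,\lambda)<\infty$ such that, for all $x,y\in\Zd$ and $t\ge\max(1,|x-y|)$,
\begin{equation}\label{e.par}
\big|p(t,x,y)-\theta^{-1}\bar p(t,x-y)\big|\indc_{\{x,y\in\C\}}\le\O_{\frac2{2d+1}}\Big(C\ell(t)\,t^{-\frac d2-\frac12}\exp\Big(-\frac{|x-y|^2}{Ct}\Big)\Big).
\end{equation}
\end{theorem}

We turn to the Green's function. For $d\ge3$, let
\[
g(x,y):=\int_0^\infty p(t,x,y)\,dt,\qquad \bar g(x):=\frac{\Gamma(d/2-1)}{2\pi^{d/2}\bar\sigma^2\theta}|x|^{2-d},\qquad K(y):=0 .
\]
For $d=2$, let
\[
g(x,y):=\int_0^\infty\big(p(t,x,y)-p(t,y,y)\big)dt,\quad\bar g(x):=-\frac{\log|x|}{\pi\bar\sigma^2\theta},\quad K(y):=\lim_{x\to\infty}\big(g(x,y)-\bar g(x-y)\big).
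\]
The limit exists by~\cite[Theorem 2]{DG}.

\begin{theorem}\label{t.ell}
There exists $C(d,\p,\lambda)<\infty$ such that, for all distinct $x,y\in\Zd$,
\begin{gather}
\big|g(x,y)-\bar g(x-y)-K(y)\big|\indc_{\{x,y\in\C\}}\le\O_{\frac1d}\big(C\ell(|x-y|)\,|x-y|^{1-d}\big),\label{e.ell}\\
|K(y)|\indc_{\{y\in\C\}}\le\O_1(C).\label{e.K}
\end{gather}
\end{theorem}

Neither the exponents nor the rates can be improved.

\begin{theorem}\label{t.opt}
Assume that $\p<1$.
\begin{enumerate}
\item[(i)] Whatever the constant $C$, the estimate~\eqref{e.par} fails for every exponent $s>\frac2{2d+1}$, the estimate~\eqref{e.ell} fails for every $s>\frac1d$ and, when $d=2$, the estimate~\eqref{e.K} fails for every $s>1$.
\item[(ii)] If $\ell$ is replaced by a function which is $o(\ell)$ at infinity, then~\eqref{e.par} and~\eqref{e.ell} fail for every $s>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
By the FKG inequality $\P[x,y\in\C]\ge\theta^2$, so the indicators may be replaced by the conditioning used in~\cite{DG}. Since $2(d-1)/d\ge1$, the conjectured integrability of the two error terms is false in every dimension, while the conjectured bound on $K$ is true. The form of the estimate proved in~\cite{DG}, with a minimal time, is recovered in Remark~\ref{r.min} with an explicit exponent.
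\end{remark}

The proofs require the following regularity estimate. In~\cite{AD}, the corresponding estimate is stated in $L^2$, and its minimal scale has an unspecified stretched exponential moment.

\begin{theorem}\label{t.lip}
There exist $C(d,\p,\lambda)<\infty$ and a stationary field $\M(y)\le\O_1(C)$ such that, if $\M(y)\le r\le R$ and $u$ is $\a$-harmonic in $\C\cap B_R(y)$, then
\[
\osc_{\C\cap B_r(y)}u\le C\frac rR\osc_{\C\cap B_R(y)}u .
\]
\end{theorem}

\subsection{Strategy of the proof}

We fix an integer $n$ and ask what can happen with probability $e^{-n}$. At this cost, one can enclose a box of volume $V=n^{d/(d-1)}$ and join it to the cluster by a single path of length $n$. The walk stays in this trap for a time $T=nV$, during which the heat kernel is of order $1/V$. The normalized error is then
\[
T^{\frac{d+1}2}V^{-1}=n^{d+\frac12},
\]
which explains the exponent $2/(2d+1)$. For the Green's function, the path alone gives the normalized error $n^d$.

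We show that nothing worse occurs. The first step is a Nash inequality with an additional term $T\En(f)$. It gives a Gaussian bound whose prefactor matches the example, and this settles all times $t\le n^4$.

For $t\ge n^4$, we prove that the relative error is at most $n^2\ell(t)t^{-1/2}$. Theorem~\ref{t.lip} bounds by $Cn$ the increment of the corrector across a bond. A concentration inequality which only involves open bonds then bounds the corrector and the weak norm of its flux by $n^2\ell$. A two-scale expansion yields the square root of the desired error, and the semigroup property squares it.

\subsection{Related results}

Gaussian bounds on the cluster were proved by Barlow~\cite{Ba}. Quantitative homogenization on the cluster began with Armstrong and Dario~\cite{AD}. The optimal spatial scaling of the corrector and of its flux was obtained by Dario~\cite{Da} and Gu~\cite{Gu}, with a small exponent $s$. Gloria and Qi~\cite{GQ}, who treat positive conductances under moment conditions, note that the optimal integrability on the cluster is unclear. To our knowledge, the best previous estimates for the Green's functions are those of~\cite{DG}; they are applied to couplings with Brownian motion in~\cite{GSX}. For uniformly elliptic equations, the optimal rates are in~\cite[Chapter 9]{AKM}.

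Several of our arguments have well-known sources. The isoperimetric estimate is a variant of those of Barlow~\cite{Ba} and Pete~\cite{Pe}. Growing level sets by isoperimetry is an idea of Lyons, Morris and Schramm~\cite{LMS}, and the truncation used for the Nash inequality is the area opening of image analysis. The Lipschitz iteration is that of Avellaneda and Lin~\cite{AL}, in the form of Armstrong and Smart~\cite{AS}. Sensitivity estimates for correctors go back to Naddaf and Spencer and to Gloria and Otto~\cite{GO}, and were brought to the cluster in~\cite{Da}. The two-scale expansion of the heat kernel and the use of the semigroup property follow~\cite{AKM,DG}.

\subsection{Further outlook}

Theorem~\ref{t.par} concerns fixed $t,x,y$. Our method also gives an almost sure bound which is uniform in $x$, with an additional factor $\log^2t$ (Remark~\ref{r.min}). We do not determine the best such factor. It is tied to the optimal integrability of the corrector, for which we obtain the exponent $\frac12$ and make no claim of optimality.

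\subsection{Organization of the article}

Section~\ref{s.prel} collects the tools. Section~\ref{s.reg} contains the heat kernel bounds and the proof of Theorem~\ref{t.lip}, and Section~\ref{s.corr} the estimates on the corrector and the flux. Theorems~\ref{t.par}, \ref{t.ell} and~\ref{t.opt} are proved in Sections~\ref{s.par}, \ref{s.ell} and~\ref{s.opt}. Appendix~\ref{s.app} contains two concentration estimates.

\subsection{Notation and assumptions}

\subsubsection{General notation}
Constants $c,C$ depend on $d,\p,\lambda$ and change from line to line. Minimal scales are taken larger than a large constant, and radii are rounded to integers when needed. We write $|x|$ for the Euclidean norm, $\langle x\rangle:=1+|x|$, and $\|\cdot\|_q$ for the norm of $L^q(\P)$. The balls $B_r(x)\subseteq\Zd$ and the diameters refer to the $\ell^\infty$ distance. We let $\pi(z)$ be the point of $\C$ closest to $z$ in this distance, with ties broken lexicographically.

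A bond is written $e=\{e^-,e^+\}$ with $e^+=e^-+e_i$, and is identified with $e^-$ in distances. Functions on $\C$ are extended by zero, and we set
\begin{gather*}
\nabla u(e):=u(e^+)-u(e^-),\qquad D_iu(z):=u(z+e_i)-u(z),\\
j_i[u](z):=\a(\{z,z+e_i\})D_iu(z),\qquad \En_U(u):=\sum_{e\subseteq U}\a(e)|\nabla u(e)|^2 .
\end{gather*}
We write $\En:=\En_{\Zd}$, and $\En(u,v)$ for the associated bilinear form. Connectedness in $\C$ refers to open bonds, and $\partial S$ is the set of open bonds with exactly one endpoint in $S$. A function on $\C\cap B_r$ is \emph{harmonic in $B_r$} if $\nabla\cdot\a\nabla u=0$ on $\C\cap B_{r-1}$. We use the Caccioppoli inequality in the following form: if $|\nabla\cdot\a\nabla u|\le A$ on $\C\cap B_{2r-1}$ and $\omega:=\osc_{\C\cap B_{2r}}u$, then
\begin{equation}\label{e.cacc}
\En_{B_r}(u)\le Cr^{d-2}\omega^2+Cr^dA\,\omega .
\end{equation}

\subsubsection{Gaussian weights}
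For $t\ge1$, the symbol $\Phi(t,x)$ stands for
\[
Ct^{-d/2}\exp\Big(-\frac{|x|^2}{C(t+|x|)}\Big),
\]
where $C$ may grow from one occurrence to the next. This absorbs powers of $1+|x|/\sqrt t$, shifts of $x$ of order $\sqrt t$, and changes of $t$ by a bounded factor. We have $|\nabla^k\bar p|\le t^{-k/2}\Phi$ for $k\le3$. Since $(t,x)\mapsto|x|^2/(t+|x|)$ is subadditive, for $1\le s\le t$,
\begin{equation}\label{e.conv}
\begin{gathered}
\sum_z\Phi(s,z)\Phi(t,x-z)\le\Phi(s+t,x),\\
\sum_z(\sqrt s+|z|)\Phi(s,z)\max_{0\le\vartheta\le1}\Phi(t,x+\vartheta z)\le\sqrt s\,\Phi(t,x).
\end{gathered}
\end{equation}

\subsubsection{Estimates at cost $n$}
Throughout the article, $n\ge1$ is an integer and $\rho:=n^2$. A random variable $Y\ge0$ is \emph{negligible} if $\|Y\|_q\le C_qe^{-c_qn}$ for every $q<\infty$. For deterministic $A>0$, we write
\[
X\preceq A\qquad\text{if}\qquad|X|\le A(C+Y)\ \text{ with $Y$ negligible}.
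\]
All constants are uniform in $n$ and in the space and time variables. The H\"older and Minkowski inequalities give the following rules.
\begin{enumerate}
\item[(R1)] Bounds $\preceq$ may be multiplied, summed and integrated. They are preserved by a maximum over $Cn^C$ terms.
\item[(R2)] If $\P[|X|>CA]\le Ce^{-cn}$ and $\|X\|_q\le C_qn^{C_q}A$ for all $q$, then $X\preceq A$.
\item[(R3)] If $X\preceq A$, then $\P[|X|>CA]\le Ce^{-cn}$ and $\|X\|_q\le C_qA$.
\end{enumerate}
If $0\le X\le\O_1(C)$, then $X\preceq n$, and $X^C\indc_{\{X>n\}}$ is negligible. If $X$ does not depend on $n$ and $\P[X>Cn^{1/s}A]\le Ce^{-cn}$ for all $n$, then $X\le\O_s(CA)$.

\section{Preliminaries}\label{s.prel}

\subsection{Supercritical percolation}

We say that $z$ is \emph{$m$-good} if an open path joins $B_{m/3}(z)$ to the complement of $B_{3m}(z)$, and any two open paths of diameter at least $m$ in $B_{10m}(z)$ are joined by an open path in $B_{20m}(z)$. We use three classical estimates, for which we refer to~\cite[Theorem 5]{PP}, \cite[Chapters 7 and 8]{Gr} and~\cite[Theorem 1.1]{AP}:
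\begin{align}
\P[z\text{ is not $m$-good}]&\le Ce^{-cm},\label{e.good}\\
\P[\text{the cluster of $z$ is finite and has diameter at least }m]&\le Ce^{-cm},\label{e.fin}\\
\P[x,x'\in\C\text{ are at graph distance more than }C|x-x'|]&\le Ce^{-c|x-x'|}.\label{e.chem}
\end{align}

\begin{proposition}\label{p.geom}
There is a stationary field $\X(y)\le\O_1(C)$ such that the following hold for every $m\ge\X(y)$.
\begin{enumerate}
\item[(P1)] Let $S\subseteq\C$ be finite, connected, and meet $B_{m^{10}}(y)$. If $S$ has diameter at least $m$, or at least $m^{d/(d-1)}$ points, then $|\partial S|\ge c|S|^{(d-1)/d}$.
\item[(P2)] For $z\in B_{m^{10}}(y)$, the set $\C\cap B_m(z)$ has at least $cm^d$ points, and any two of them are joined by an open path of length at most $Cm$.
\item[(P3)] Every finite cluster meeting $B_{m^{10}}(y)$ has diameter less than $m$.
\end{enumerate}
\end{proposition}

\begin{proof}
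It suffices to show that, for each large integer $m$, these properties fail with probability at most $Ce^{-cm}$. For (P3) this is~\eqref{e.fin}.

We prove (P1) with the ball $B_{2m^{10}}(y)$ and the diameter $m/4$. Tile $\Zd$ by blocks of a large fixed size $m_0$, and call a block good if its center is $m_0$-good. Let $\Gamma$ be the exterior boundary of the set of blocks meeting $S$. It is $*$-connected~\cite{Ti}. Projecting along the axes shows that $|\Gamma|\ge c\max(|S|^{(d-1)/d},\operatorname{diam}S)\ge cm$. In particular $\Gamma$ lies within distance $C|\Gamma|+2m^{10}$ of $y$.

There are at most $(Ck+2m^{10})^dC^k$ such sets $\Gamma$ of size $k$, and goodness has a finite range of dependence. By~\eqref{e.good} and a union bound, if $m_0$ is large then, outside an event of probability $Ce^{-cm}$, at least half of the blocks of each such set with $k\ge cm$ are good. A good block of $\Gamma$ contains a point outside $S$ which is joined to $S$ within distance $20m_0$ of its center. So there is a bond of $\partial S$ near each good block of $\Gamma$, and (P1) follows.

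For (P2), by~\eqref{e.good} and~\eqref{e.fin} we may assume that there is $x\in\C\cap B_{m/3}(z)$. Let $S_k$ be the component of $x$ in $\C\cap B_k(x)$. For $m/4\le k\le m/2$, the previous estimate gives $|S_{k+1}|\ge|S_k|+c|S_k|^{(d-1)/d}$, hence $|S_{m/2}|\ge cm^d$. The bound on the lengths follows from~\eqref{e.chem}, by going through a point of $\C\cap B_m(z+4me_1)$.
\end{proof}

\subsection{Homogenization on percolation clusters}

The correctors $\chi_1,\dots,\chi_d$ are functions on $\C$, defined up to constants and with stationary increments, such that $\psi_k(x):=x_k+\chi_k(x)$ is harmonic on $\C$. We set $\ab:=\frac12\theta\bar\sigma^2$ and use two known estimates. First, by~\cite[Theorem 1]{Da}, for some $s>0$,
\begin{equation}\label{e.dario}
|\chi(x)-\chi(y)|\indc_{\{x,y\in\C\}}\le\O_s\big(C\ell(|x-y|)\big).
\end{equation}
In particular $\chi$ is almost surely sublinear. Second, by~\cite[Appendix B]{DG}, which builds on~\cite{Gu}, for each $\alpha>0$ there is $s>0$ such that, with probability at least $1-Ce^{-cr^s}$, every $f$ supported in $B_r$ satisfies
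\begin{equation}\label{e.gu}
\Big|\sum_z\big(j_i[\psi_k](z)-\ab\delta_{ik}\big)f(z)\Big|\le Cr^{\alpha+\frac d2}\|Df\|_{\ell^2}.
\end{equation}
Here the constants also depend on $\alpha$. By the ergodic theorem, $\E[j_i[\psi_k]]=\ab\delta_{ik}$.

\subsection{Random walks on graphs}

The next two facts hold in every environment. The bound of Davies~\cite{Dav} gives, for all $t>0$,
\begin{equation}\label{e.davies}
p(t,x,y)\le C\exp\Big(-\frac{|x-y|^2}{C(t+|x-y|)}\Big).
\end{equation}
The following is~\cite[Theorem 1.1]{Fo}, applied with the metric $|x-y|/\sqrt{2d}$ and completed by~\eqref{e.davies} in the range $|x-y|>t$.

\begin{proposition}\label{p.folz}
Let $f$ be positive and increasing on $(0,\infty)$, with $f(2t)\le Af(t)$ and $f(t)\le t^{d/2}$. If $p(t,x,x)$ and $p(t,y,y)$ are at most $1/f(t)$ for all $t>0$, then $p(t,x,y)\le t^{d/2}f(t)^{-1}\Phi(t,x-y)$ for $t\ge1$. The constant in $\Phi$ depends only on $A$, $d$ and $\lambda$.
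\end{proposition}

\section{Decay and Lipschitz regularity of the heat kernel}\label{s.reg}

\subsection{Decay of the heat kernel}

We set $\gamma:=\frac{4d-1}{4d-4}$, so that $1<\gamma<2$.

\begin{proposition}\label{p.upper}
For $x,y\in\C$, $t\ge1$ and $m\ge\max(\X(x),\X(y))$,
\begin{equation}\label{e.upper}
p(t,x,y)\le\min\Big\{1+m^{d+\frac12}t^{-\frac12},\ \big(1+m^{2\gamma}/t\big)^{3d^2}\Big\}\,\Phi(t,x-y).
\end{equation}
\end{proposition}

\begin{proof}
Let $m\ge\X(y)$, $V:=m^{d/(d-1)}$, $T:=mV$ and $B:=B_{m^{10}}(y)$. In Steps 1 to 3, $f\ge0$ is supported in $\C\cap B$, and norms are taken with respect to the counting measure.

\step{Step 1: Small supports.} Suppose that the support of $f$ has at most $V$ points. Since $V\le m^d$, property (P2) at a scale $Cm$ shows that each of them is joined to a zero of $f$ by an open path of length at most $Cm$. Hence
\begin{equation}\label{e.small}
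\max f^2\le Cm\,\En(f),\qquad\|f\|_{\ell^2}^2\le CT\,\En(f).
\end{equation}
By additivity, the second bound also holds if each component of the support has at most $V$ points.

\step{Step 2: A Nash inequality.} For general $f$, let $f_0(x)$ be the largest $h\ge0$ such that $x$ belongs to a component of $\{f\ge h\}$ with more than $V$ points. Then $0\le f_0\le f$. If $\{x,x'\}$ is open and $f_0(x)>f_0(x')$, then $f_0(x')\ge\min(f_0(x),f(x'))$, which forces $f_0(x')=f(x')$. This has two consequences. First, $|\nabla f_0|\le|\nabla f|$ on open bonds. Second, $f_0$ is constant on each component of $\{f>f_0\}$, and such a component therefore has at most $V$ points. By Step 1, $\|f-f_0\|_{\ell^2}^2\le CT\En(f)$.

For $h>0$, every component of $\{f_0\ge h\}$ has more than $V$ points. By (P1) and the coarea formula applied to $f_0^2$, we obtain $\|f_0^2\|_{\ell^{d/(d-1)}}\le C\|f_0\|_{\ell^2}\En(f_0)^{1/2}$. Interpolating with $\ell^1$ gives the Nash inequality for $f_0$. Altogether,
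\begin{equation}\label{e.nash}
\|f\|_{\ell^2}^2\le CT\,\En(f)+C\,\En(f)^{\frac d{d+2}}\|f\|_{\ell^1}^{\frac4{d+2}}.
\end{equation}

\step{Step 3: The diagonal.} Let $p^B$ be the kernel killed outside $B$. Put $f:=p^B(t,\cdot,y)$ and $u(t):=\|f\|_{\ell^2}^2=p^B(2t,y,y)$, so that $u'=-2\En(f)$ and $\|f\|_{\ell^1}\le1$. Applying~\eqref{e.small} to $(f-1/V)_+$ gives $u\le\max f\le1/V+C(m|u'|)^{1/2}$. Integrating, we find $u(t)\le1/V+Cm/t$, which is at most $Cm/t$ for $t\le2T$.

By~\eqref{e.nash}, $-u'\ge c\min(u/T,u^{1+2/d})$. For $t\ge2T$, one of the two terms achieves the minimum on at least half of $[T,t]$. So either $u(t)\le Cu(T)e^{-ct/T}$ or $u(t)\le Ct^{-d/2}$. For $t\le m^5$, the walk leaves $B$ before time $t$ with probability at most $Ce^{-m^{10}}$. Thus
\begin{equation}\label{e.diag}
p(t,y,y)\le Ct^{-d/2}+Cmt^{-1}e^{-ct/T}\qquad\text{for }0<t\le m^5 .
\end{equation}
For $t>m^5$, we apply~\eqref{e.diag} with $t^{1/5}$ in place of $m$. Then $T\le t^{3/5}$, and $p(t,y,y)\le Ct^{-d/2}$. So~\eqref{e.diag} holds for all $t$.

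\step{Step 4: Conclusion.} We use $e^{-ct/T}\le C(T/t)^k$ with $k=\frac{d-1}2$, and then with $k=3d^2+\frac d2-1$. Since $mT^{(d-1)/2}=m^{d+1/2}$ and $m^{2\gamma}=Tm^{1/(2d-2)}$, the last term of~\eqref{e.diag} is at most
\[
Ct^{-d/2}\min\big\{m^{d+\frac12}t^{-\frac12},\,(m^{2\gamma}/t)^{3d^2}\big\}.
\]
We conclude by applying Proposition~\ref{p.folz} to each of the two bounds.
\end{proof}

\subsection{Large-scale Lipschitz regularity}

We first pass from $\ell^1$ bounds to pointwise bounds. Traps play no role here, because the level sets of a harmonic function have large diameter.

\begin{lemma}\label{l.growth}
Let $m\ge\X(y)$, $x\in\C$ and $B_r(x)\subseteq B_{m^{10}}(y)$. Let $u$ be harmonic in $B_r(x)$, and let $\varphi:B_r(x)\to\R$ satisfy $|D\varphi|\le1/r$ and $|u-\varphi|\le1$ on $\C\cap B_r(x)$. Then
\[
|u-\varphi|(x)\le C\frac mr+C\Big(r^{-d}\sum_{\C\cap B_r(x)}|u-\varphi|\Big)^{\frac1{d+1}}.
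\]
\end{lemma}

\begin{proof}
We may assume that $\delta:=(u-\varphi)(x)\ge C_1m/r$ with $C_1$ large. Put $\xi:=\varphi+2|\cdot-x|_\infty/r$ and $f:=u-\xi$. For $h\in[\delta/2,3\delta/4]$, let $S_h$ be the component of $x$ in $\{f>h\}$. It is contained in $B_{r/2}(x)$. By the maximum principle, some open path in $\{u\ge u(x)\}$ joins $x$ to the boundary of $B_m(x)$. We have $f>3\delta/4$ on this path, so (P1) applies to $S_h$.

The flux of $u$ through $\partial S_h$ vanishes, and $f$ decreases across every bond leaving $S_h$. Hence
\[
\lambda\sum_{\partial S_h}|\nabla f|\le\sum_{\partial S_h}|\nabla\xi|\le C|\partial S_h|/r .
\]
So at least half of these bonds satisfy $|\nabla f|\le C_0/r$, and $|S_{h-C_0/r}|\ge|S_h|+c|S_h|^{(d-1)/d}$. After $c\delta r$ such steps we obtain $|S_{\delta/2}|\ge c(\delta r)^d$. As $u-\varphi\ge\delta/2$ on this set, the lemma follows.
\end{proof}

\begin{proposition}\label{p.approx}
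There exist $\kappa\in(0,\frac12]$ and $\X'\le\O_1(C)$, with $\X'\ge\X(0)$, such that the following holds. If $r\ge\X'$ and $u$ is harmonic in $B_{4r}$ with $|u|\le1$, then there is $\bar u$, harmonic for the Laplacian of $\Zd$ in $B_{3r/2}$, with
\[
|D\bar u|\le C/r\qquad\text{and}\qquad\max_{\C\cap B_r}|u-\bar u|\le C(\X'/r)^\kappa .
\]
\end{proposition}

\begin{proof}
\step{Step 1: A local event.} Fix a large integer $L$ and tile $\Zd$ by the blocks $\square_b:=b+[-L/2,L/2)^d$, $b\in L\Zd$. Let $\C^L$ be the set of points $x$ joined by an open path to the boundary of $B_L(x)$. For a function $u$, let $\hat u(z)$ be its value at the point of $\C^L\cap B_{3L}(z)$ closest to $z$, and $\hat u(z):=0$ if this set is empty. Fix $\zeta\ge0$ supported in $B_L$, with $\sum\zeta=1$ and $|D^k\zeta|\le CL^{-d-k}$ for $k\le2$. Set
\[
U:=\zeta*\hat u,\qquad F:=\zeta*j[u]-\ab DU,\qquad\En_b:=\En_{B_{20L}(b)}(u).
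\]
Call $b$ \emph{homogenized} if $|F|\le L^{-(d+1)/2}\En_b^{1/2}$ on $\square_b$, for every $u:B_{30L}(b)\to\R$ such that $\nabla\cdot\a\nabla u=0$ in $B_{30L-1}(b)$. This event depends only on the bonds in $B_{30L}(b)$. We claim that it has probability at least $1-Ce^{-cL^s}$ for some $s>0$.

Fix a small $\alpha>0$. With such a probability, $\X\le L^\alpha$ on $B_{30L}(b)$, the oscillation of $\chi$ on $\C\cap B_{3L}(b)$ is at most $L^\alpha$, and~\eqref{e.gu} holds in $B_{3L}(b)$. By (P3), $\C^L$ and $\C$ then coincide near $b$, and $u$ is constant on the finite clusters there. By (P2),
\[
\|D\hat u\|_{\ell^2(B_{3L}(b))}^2\le CL^{(d+1)\alpha}\En_b .
\]
Let $x\in\square_b$ and $\zeta_x:=\zeta(x-\cdot)$. We test the equation of $\psi_i$ with $\zeta_xu$ and that of $u$ with $\zeta_x\chi_i$. This gives
\[
F_i(x)=\sum_{z,l}D_l\zeta_x(z)\Big(j_l[u](z)\,\chi_i(z+e_l)-\big(j_l[\psi_i](z)-\ab\delta_{il}\big)\hat u(z+e_l)\Big).
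\]
We may subtract constants from $\chi_i$ and $\hat u$. By~\eqref{e.gu} and the Poincar\'e inequality on $\Zd$, the right side is at most $CL^{C\alpha-1-d/2}\En_b^{1/2}$. The claim follows by taking $\alpha$ small.

\step{Step 2: Counting exceptional blocks.} For an integer $m$, let $L:=\lfloor m^{1/(6d)}\rfloor$. Consider the event that, among the points $b\in L\Zd\cap B_{m^3}$, at most $m/L$ are not $L$-good and at most $m$ are not homogenized. Any $k$ blocks contain $k/C$ blocks for which these events are independent. For large $m$, the complement thus has probability at most
\[
\big(Cm^{3d}e^{-cL}\big)^{m/(CL)}+\big(Cm^{3d}e^{-cL^s}\big)^{m/C}\le Ce^{-cm}.
\]
Let $\X'\ge\X(0)$ be a scale above which this event always holds. Then $\X'\le\O_1(C)$.

\step{Step 3: Approximation in $\ell^1$.} Take $m:=\max(\X',\sqrt r)$, and extend $u$ by zero on the finite clusters. By the Caccioppoli inequality, the sum of $\En_b$ over the blocks meeting $B_{2r}$ is at most $Cr^{d-2}$.

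If $b$ is $L$-good, then $\osc_{B_{2L}(b)}\hat u\le CL^{d/2}\En_b^{1/2}$, so $|F|$ and $|U-\hat u|$ are at most $CL^{d/2}\En_b^{1/2}$ on $\square_b$. For every $b$, we have $|F|\le C\En_b^{1/2}+C/L$ and $|U-\hat u|\le2$ on $\square_b$. We sum over the homogenized blocks and over the two exceptional families, using the Cauchy--Schwarz inequality:
\begin{align*}
\|F\|_{\ell^1(B_{2r})}&\le CL^{-\frac12}r^{d-1}+CL^{\frac{3d}2}m^{\frac12}r^{\frac d2-1}+CmL^{d-2}\le C\varepsilon r^{d-1},\\
\|U-\hat u\|_{\ell^1(B_{2r})}&\le CL^dr^{d-1}+CmL^{d-1}\le C\varepsilon r^d,
\end{align*}
where $\varepsilon:=m/r+m^{-1/(12d)}$.

The field $\zeta*j[u]$ has zero lattice divergence in $B_{2r}$. So the lattice Laplacian of $U$ is the divergence of $-F/\ab$. The fundamental solution of the lattice Laplacian has gradient $O(\langle z\rangle^{1-d})$. Subtracting from $U$ the potential generated by $F\indc_{B_{2r}}$, we obtain a lattice harmonic function $\bar u$ in $B_{2r-1}$ with $\|U-\bar u\|_{\ell^1(B_{2r})}\le C\varepsilon r^d$. Interior estimates give $|\bar u|+r|D\bar u|\le C$ in $B_{3r/2}$.

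\step{Step 4: Conclusion.} We have $\hat u=u$ on $\C$. Lemma~\ref{l.growth}, applied in $B_{r/2}(x)$ after dividing by a constant, gives $|u-\bar u|\le C\varepsilon^{1/(d+1)}$ on $\C\cap B_r$. By the choice of $m$, this is at most $C(\X'/r)^\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.lip}]
Take $y=0$ and $\M(0):=C\X'$, with $C$ large. Set
\[
\omega(r):=r^{-1}\osc_{\C\cap B_r}u,\qquad H(r):=r^{-1}\inf_{l\text{ affine}}\max_{\C\cap B_r}|u-l| .
\]
For $r\ge\M(0)$, property (P2) shows that every point of $B_r$ is within distance $r(\X'/r)^{1/2}$ of $\C$. So the slope of an affine function is bounded by $C/r$ times its oscillation on $\C\cap B_r$.

Let $l$ be optimal for $H(4r)$, and let $\bar u$ be given by Proposition~\ref{p.approx} after normalizing $u$. Both $l$ and $\bar u$ have gradient at most $C\omega(4r)$. Therefore
\[
\max_{B_{r/2}}|\bar u-l|\le4rH(4r)+Cr(\X'/r)^\kappa\omega(4r).
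\]
The interior bound on the second differences of $\bar u-l$ gives, for a small fixed $\vartheta$ and $r_k:=\vartheta^kR\ge\M(0)$,
\[
H(r_{k+1})\le\tfrac12H(r_k)+C(\X'/r_k)^\kappa\omega(r_k).
\]
The optimal slopes at the scales $r_k$ and $r_{k+1}$ differ by at most $C(H(r_k)+H(r_{k+1}))$. Summing, we get
\[
\omega(r_k)\le C\omega(R)+C\sum_{i\le k}H(r_i)\le C\omega(R)+C\sum_{i<k}(\X'/r_i)^\kappa\omega(r_i).
\]
The coefficients $(\X'/r_i)^\kappa$ have a bounded sum, so the discrete Gronwall lemma gives $\omega(r_k)\le C\omega(R)$.
\end{proof}

Letting $R\to\infty$ shows that sublinear harmonic functions on $\C$ are constant, and that
\begin{equation}\label{e.oscpsi}
\osc_{\C\cap B_r(y)}\psi\le Cr\qquad\text{for }r\ge\M(y).
\end{equation}
By a union bound, there is a stationary field $\Y(z)\le\O_1(C)$ such that $\max(\X,\M)\le m$ on $B_{m^{10}}(z)$ for every $m\ge\Y(z)$.

\subsection{Decay of the gradient of the heat kernel}

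\begin{lemma}\label{l.grad}
Let $y\in\C$, $z\in\Zd$ and $M:=\max(\Y(z),\X(y))$. If $M^2\le r\le5\sqrt t$, then $u:=p(t,\cdot,y)$ satisfies
\[
r^{-1}\osc_{\C\cap B_r(z)}u+\big(r^{-d}\En_{B_r(z)}(u)\big)^{\frac12}\le t^{-\frac12}\Phi(t,z-y).
\]
\end{lemma}

\begin{proof}
For $R\ge r$, we have $\X\le\sqrt R$ on $B_R(z)$. By~\eqref{e.upper}, the walk started in $B_R(z)$ is outside this ball at time $CR^2$ with probability at least $\frac12$. Its mean exit time is thus at most $CR^2$.

Let $x\in\C\cap B_{20\sqrt t}(z)$ and $s\in[t,2t]$. By~\eqref{e.upper}, $p(s,x,y)\le\Phi(t,z-y)$. By the spectral theorem,
\[
|\partial_s^2p(s,x,y)|\le Cs^{-2}\big(p(s/2,x,x)\,p(s/2,y,y)\big)^{1/2}\le Ct^{-2-d/2}.
\]
Interpolating these two bounds on $[t,2t]$, we obtain $|\nabla\cdot\a\nabla u(x)|=|\partial_tp(t,x,y)|\le A:=t^{-1}\Phi(t,z-y)$.

Put $r_k:=2^kr$, and let $k_1$ be such that $10\sqrt t<r_{k_1}\le20\sqrt t$. Let $u_k$ be harmonic in $B_{r_k}(z)$ with the boundary values of $u$. The bound on the exit time gives $|u-u_k|\le CAr_k^2$. We apply Theorem~\ref{t.lip} to each $u_k-u_{k+1}$ and to $u_{k_1}$:
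\[
\osc_{\C\cap B_r(z)}u\le C\sum_{k\le k_1}2^{-k}Ar_k^2+rt^{-\frac12}\Phi(t,z-y)\le rt^{-\frac12}\Phi(t,z-y).
\]
The same bound holds in $B_{2r}(z)$, and~\eqref{e.cacc} gives the estimate on the energy.
\end{proof}

We extend the heat kernel to $\Zd$ by setting $\tilde p(t,z,y):=p(t,\pi(z),y)$ if $y\in\C$ and $|\pi(z)-z|_\infty\le\sqrt t$, and $\tilde p(t,z,y):=0$ otherwise.

\begin{proposition}\label{p.grad}
For $t\ge\rho^2$ and $y,z\in\Zd$, the function $u:=\tilde p(t,\cdot,y)$ satisfies
\[
\max_{B_{4\rho}(z)}u\preceq\Phi(t,z-y),\qquad \rho^{-1}\osc_{B_{4\rho}(z)}u+\rho^{-d}\sum_{\C\cap B_\rho(z)}|j[u]|\preceq t^{-\frac12}\Phi(t,z-y).
\]
\end{proposition}

\begin{proof}
Let $M$ be as in Lemma~\ref{l.grad} and $m:=\max(M,n)$. If $M^2\le\sqrt t$, every point of $B_{4\rho}(z)$ is within distance $m$ of $\C$. Then~\eqref{e.upper} and Lemma~\ref{l.grad} with $r=5m^2$ give the bounds up to a factor $(m/n)^C\preceq1$. If $M^2>\sqrt t$, then $M>n$, and~\eqref{e.upper} alone gives them up to the negligible factor $M^C\indc_{\{M>n\}}$.
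\end{proof}

\section{Estimates on the corrector and the flux}\label{s.corr}

In this section, $\g$ denotes one of the centered fields $j_i[\psi_k]-\ab\delta_{ik}$ or $\indc_\C-\theta$.

\begin{proposition}\label{p.corr}
\begin{enumerate}
\item[(i)] For $x,y\in\Zd$, we have $(\chi(x)-\chi(y))\indc_{\{x,y\in\C\}}\preceq\rho\,\ell(|x-y|)$.
\item[(ii)] Let $R\ge\rho$, and let $h$ be deterministic, supported in $B_R$, with $|h(z)|\le(\rho+|z|)^{1-d}$ and $|Dh(z)|\le(\rho+|z|)^{-d}$. Then $\sum_zh(z)\g(z)\preceq\rho\,\ell(R)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The case $\g=\indc_\C-\theta$ is Lemma~\ref{l.density}. For the other statements we use Lemma~\ref{l.conc}, with $A=n\ell(R)$.

\step{Step 1: Dipoles.} For an open bond $e$ of $\C$, set
\[
G_e:=\int_0^\infty\big(p(t,\cdot,e^+)-p(t,\cdot,e^-)\big)\,dt,
\]
and set $G_e:=0$ for the other bonds. Proposition~\ref{p.grad} with $n=1$ bounds the gradient of $p$ along an open bond by $C_qt^{-1/2}\Phi$ in $L^q(\P)$. By the semigroup property and~\eqref{e.conv}, the mixed second gradient is bounded by $C_qt^{-1}\Phi$. We integrate in time, using~\eqref{e.davies} for $t\le2$:
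\begin{equation}\label{e.dip}
\|G_e(z)\|_q\le C_q\langle z-e\rangle^{1-d},\qquad\|j[G_e](z)\|_q\le C_q\langle z-e\rangle^{-d}.
\end{equation}
For neighbors $z,z'$, the points $\pi(z),\pi(z')$ are joined by an open path in $B_{C\X(z)}(z)$. By H\"older's inequality and the exponential tail of $\X$, the bounds~\eqref{e.dip} therefore also hold for $G_e\circ\pi$ and $D(G_e\circ\pi)$. Moreover $-\nabla\cdot\a\nabla G_e=\delta_{e^+}-\delta_{e^-}$, and $G_e$ tends to zero at infinity by the Borel--Cantelli lemma.

Let $w$ be finitely supported in $\C$ with zero sum, and let $P_t$ be the semigroup. By the spectral theorem,
\[
\|w\|_*^2:=\sup_{f\in\ell^2(\C)}\frac{\langle w,f\rangle^2}{\En(f)}=\int_0^\infty\langle w,P_tw\rangle\,dt,
\]
and $v:=\int_0^\infty P_tw\,dt$ has energy at most $\|w\|_*^2$. As $\nabla v(e)=\langle w,G_e\rangle$, we obtain
\begin{equation}\label{e.bessel}
\lambda\sum_e\langle w,G_e\rangle^2\le\|w\|_*^2,\qquad 0\le\nabla G_e(e)=\|\delta_{e^+}-\delta_{e^-}\|_*^2\le1/\a(e).
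\end{equation}

\step{Step 2: Resampling an open bond.} Let $e$ be open, and let primes refer to the environment in which $\a(e)$ is resampled. Let $X_e$ be the larger of the values of $\Y(e^-)$ in $\a$ and in the environment with $e$ closed; the second is omitted if $\p=1$. Then $X_e\le\O_1(C)$. If $e$ is not in $\C$, nothing changes. Otherwise there are two cases.

Suppose that $\C'=\C$. Since sublinear harmonic functions are constant, we have, up to a constant,
\begin{equation}\label{e.resample}
\psi'-\psi=-(\a'(e)-\a(e))\nabla\psi'(e)\,G_e .
\end{equation}
If $\a'(e)>0$, this and~\eqref{e.bessel} give $|\nabla\psi'(e)|\le\lambda^{-1}|\nabla\psi(e)|$. So by~\eqref{e.oscpsi}, $|\nabla\psi'(e)|\le CX_e$ whatever the value of $\a'(e)$.

Suppose instead that $\a'(e)=0$ and that a finite set $D$ is cut off from $\C$. Then $\psi$ is constant on $D\cup e$, so $\psi'=\psi$ on $\C'$ and the flux is unchanged. By (P3), $D$ has diameter less than $X_e$. By (P2), $\pi'(z)=\pi(z)$ outside $B_{CX_e}(e^-)$. Inside this ball, $|\psi(\pi'(z))-\psi(\pi(z))|\le CX_e$ by~\eqref{e.oscpsi}.

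In both applications below we find a function $w$ such that
\begin{equation}\label{e.two}
\sum_e\langle w,G_e\rangle^2\preceq\ell(R)^2\qquad\text{and}\qquad\sum_e\|\langle w,G_e\rangle\|_q^2\le C_q\ell(R)^2 .
\end{equation}
Since $X_e^2\le n^2+X_e^2\indc_{\{X_e>n\}}$ and the last term is negligible, this implies
\begin{equation}\label{e.V}
\sum_eX_e^2\langle w,G_e\rangle^2\preceq n^2\ell(R)^2 .
\end{equation}

\step{Step 3: The flux.} Define $w$ by $\langle w,f\rangle:=\sum_zh(z)j_i[f](z)$, and let $F:=\langle w,\psi_k\rangle$. By Step 2, resampling an open bond $e$ changes $F$ by at most $CX_e(|\langle w,G_e\rangle|+|h(e^-)|)$. We have $\|w\|_*^2\le\sum h^2\le C\ell(R)^2$, which gives the first bound in~\eqref{e.two}.

For the second, write $x:=e^-$. We claim that
\[
\|\langle w,G_e\rangle\|_q\le C_q\langle x\rangle^{1-d}\min(1,R/\langle x\rangle).
\]
For $|x|\le10$ or $|x|\ge CR$, this follows directly from~\eqref{e.dip}. Otherwise, split $h=h_1+h_2$ with a cutoff, so that $h_1$ is supported in $\{|z-x|\le|x|/2\}$ and $h_2$ vanishes on $\{|z-x|\le|x|/4\}$. The contribution of $h_2$ is again bounded by~\eqref{e.dip}. For $h_1$, we test the equation of $G_e$ with $h_1\xi$, where $\xi(z):=(z-x)_i$:
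\[
\sum_zh_1(z)j_i[G_e](z)=\nabla(h_1\xi)(e)-\sum_{z,l}j_l[G_e](z)\,\xi(z+e_l)D_lh_1(z).
\]
As $|h_1|\le C\langle x\rangle^{1-d}$ and $|Dh_1|\le C\langle x\rangle^{-d}$, the claim follows from~\eqref{e.dip}. Thus~\eqref{e.two} holds, and Lemma~\ref{l.conc} proves (ii).

\step{Step 4: The corrector.} By~\eqref{e.oscpsi}, we may assume that $R:=|x-y|\ge\rho$. Define $w$ and $F$ by
\[
\langle w,f\rangle:=\frac1{|B_\rho|}\sum_{z\in B_\rho}\big(f(\pi(x+z))-f(\pi(y+z))\big),\qquad F:=\langle w,\psi_k\rangle .
\]
By stationarity, $\E[F]$ is an additive function of $x-y$. By~\eqref{e.dario}, it therefore equals $(x-y)_k$. By~\eqref{e.oscpsi}, on $\{x,y\in\C\}$ we have $F-\psi_k(x)+\psi_k(y)\preceq\rho$. So it suffices to prove that $F-\E[F]\preceq\rho\ell(R)$.

By Step 2, resampling an open bond $e$ changes $F$ by at most
\[
CX_e|\langle w,G_e\rangle|+CX_e^{d+1}\rho^{-d}\indc_{\{\dist(e,\{x,y\})\le C\rho+CX_e\}}.
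\]
The squares of the second terms have sum $\preceq\rho^dn^{2d+2}\rho^{-2d}=n^2$. It remains to check~\eqref{e.two}. The second bound there follows from~\eqref{e.dip}: use the estimate on $G_e\circ\pi$ for bonds within distance $CR$ of $x$, and the estimate on its gradient for the others.

By~\eqref{e.bessel} and (R2), the first bound follows if we show that $\|w\|_*\le C\ell(R)$ when $\Y(x),\Y(y)\le n$. On this event, by (P2), the value $f(\pi(z))$ differs from the mean of $f$ over $\C\cap B_n(z)$ by at most $C(n\En_{B_{Cn}(z)}(f))^{1/2}$, for $z\in B_\rho(x)\cup B_\rho(y)$. The average of these differences is at most $C(n^{d+1}\rho^{-d}\En(f))^{1/2}\le C\En(f)^{1/2}$. Hence $\|w-\mu\|_*\le C$, where $\mu$ is a difference of two probability measures on $\C$, supported in $B_{2\rho}(x)$ and $B_{2\rho}(y)$, with densities at most $C\rho^{-d}$. We bound $\langle\mu,P_t\mu\rangle$ by $\|\mu\|_{\ell^2}^2$, by~\eqref{e.upper} and by Lemma~\ref{l.grad} on three successive intervals:
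\[
\|\mu\|_*^2\le C\int_0^{\rho^2}\rho^{-d}\,dt+C\int_{\rho^2}^{R^2}t^{-\frac d2}\,dt+C\int_{R^2}^\infty Rt^{-\frac{d+1}2}\,dt\le C\ell(R)^2 .
\]
Lemma~\ref{l.conc} now proves (i).
\end{proof}

We need to test $\g$ against random functions.

\begin{lemma}\label{l.pair}
Let $R\ge\rho$, and let $\Lambda>0$ be deterministic and summable on $\Zd$. Suppose that a random function $f$ on $\Zd$ satisfies $\max_{B_{3\rho}(z)}|f|\preceq R\Lambda(z)$ and $\osc_{B_{3\rho}(z)}f\preceq\rho\Lambda(z)$ for all $z$. Then
\[
\sum_z\g(z)f(z)\preceq\rho\,\ell(R)\sum_z\Lambda(z).
\]
\end{lemma}

\begin{proof}
Extend $f$ to $\R^d$ as a constant on each unit cell. Let $\eta$ be a smooth even probability density supported in the ball of radius $\frac12$. Put $\eta_r:=r^{-d}\eta(\cdot/r)$ and $f_\rho:=f*\eta_\rho$. On the cell of $z$, we have $f_\rho\preceq R\Lambda(z)$ and $\nabla f_\rho\preceq\Lambda(z)$.

By~\eqref{e.oscpsi} and~\eqref{e.cacc}, $\rho^{-d}\sum_{B_\rho(z)}|\g|\preceq1$. Hence $\sum\g\,(f-f_\rho*\eta_\rho)\preceq\rho\sum\Lambda$. Next, $\eta_\rho=\eta_R+\nabla\cdot H$ with $H(x):=\int_\rho^Rr^{-1}x\,\eta_r(x)\,dr$. Therefore
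\[
\sum_z\g(z)\,f_\rho*\eta_\rho(z)=\int f_\rho(x)\sum_z\g(z)\eta_R(z-x)\,dx+\int\nabla f_\rho(x)\cdot\sum_z\g(z)H(z-x)\,dx .
\]
Up to a constant factor and a translation, $R\eta_R$ and the components of $H$ satisfy the assumptions of Proposition~\ref{p.corr}(ii). We conclude by (R1).
\end{proof}

\section{Quantitative homogenization of the heat kernel}\label{s.par}

We write $\err_t(x,y):=\big(p(t,x,y)-\theta^{-1}\bar p(t,x-y)\big)\indc_{\{x,y\in\C\}}$.

\begin{proposition}\label{p.main}
For $t\ge\rho^2$ and $x,y\in\Zd$, we have $\err_t(x,y)\preceq\rho\,\ell(t)\,t^{-\frac12}\Phi(t,x-y)$.
\end{proposition}

\subsection{The two-scale expansion}

\begin{lemma}\label{l.weak}
For $\rho^2\le\tau\le t$ and $x,y\in\Zd$, on the event $\{y\in\C\}$,
\[
\sum_{z\in\C}p(t,z,y)\,\bar p(\tau,z-x)-\bar p(t+\tau,x-y)\preceq\rho\,\ell(t)\,\tau^{-\frac12}\Phi(t,x-y).
\]
\end{lemma}

\begin{proof}
Normalize the corrector by $\chi(y)=0$. For $\rho^2\le s\le t$, put $s':=t+\tau-s$ and
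\[
p_s:=\tilde p(s,\cdot,y),\qquad\varphi:=\bar p(s',\cdot-x),\qquad W:=\varphi+\sum_k\chi_k\partial_k\varphi,\qquad I(s):=\sum_{z\in\C}p_s(z)W(z).
\]
By Proposition~\ref{p.corr}(i), $\max_{B_{2\rho}(z)}|\chi|\preceq\rho\ell(\rho+|z-y|)$. When multiplied by $\Phi(s,z-y)$, the factor $\ell(\rho+|z-y|)$ may be replaced by $\ell(t)$.

\step{Step 1: The endpoints.} By Proposition~\ref{p.grad} and~\eqref{e.conv}, the corrector contributes $\preceq\rho\ell(t)\tau^{-1/2}\Phi(t,x-y)$ to each of $I(t)$ and $I(\rho^2)$. Since $p_{\rho^2}$ has mass one on $\C$, the second inequality in~\eqref{e.conv} gives
\[
\sum_{z\in\C}p_{\rho^2}(z)\,\bar p(t+\tau-\rho^2,z-x)-\bar p(t+\tau,x-y)\preceq\rho t^{-\frac12}\Phi(t,x-y).
\]
It remains to estimate $I(t)-I(\rho^2)$.

\step{Step 2: The derivative.} We have $I'=\sum_\C p_s\partial_sW-\En(p_s,W)$ and $\partial_s\varphi=-\frac12\bar\sigma^2\Delta\varphi$. Across an open bond $\{z,z+e_l\}$ of $\C$,
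\[
D_lW(z)=\sum_k\partial_k\varphi(z)D_l\psi_k(z)+O\Big(\big(1+|\chi(z+e_l)|\big)s'^{-1}\Phi(s',z-x)\Big).
\]
Testing the equation of $\psi_k$ with $p_s\partial_k\varphi$ gives
\[
\sum_{z,l}j_l[p_s](z)\,\partial_k\varphi(z)D_l\psi_k(z)=-\sum_{z,l}j_l[\psi_k](z)\,p_s(z+e_l)D_l\partial_k\varphi(z).
\]
Set $R:=\min(s,s')^{1/2}$ and $A_s:=\rho\ell(t)R^{-1}s'^{-1}\Phi(t,x-y)$. By Proposition~\ref{p.grad} and~\eqref{e.conv}, the remainder in $D_lW$ and the term $\chi\cdot\nabla\partial_s\varphi$ contribute $\preceq A_s$ to $I'$. So, up to an error $\preceq A_s$, the derivative $I'$ equals
\[
\sum_{z,k,l}j_l[\psi_k](z)\,p_s(z+e_l)D_l\partial_k\varphi(z)-\frac{\bar\sigma^2}2\sum_z\indc_\C(z)\,p_s(z)\Delta\varphi(z).
\]
We apply Lemma~\ref{l.pair} to both sums, with $\Lambda(z):=R^{-1}s'^{-1}\Phi(s,z-y)\Phi(s',z-x)$. Its assumptions follow from Proposition~\ref{p.grad}. It replaces $j_l[\psi_k]$ by $\ab\delta_{kl}$ and $\indc_\C$ by $\theta$, at a cost $\preceq A_s$. Since $\ab=\frac12\theta\bar\sigma^2$, what is left is
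\[
\ab\sum_{z,l}p_s(z)\big(D_l\partial_l\varphi(z-e_l)-\partial_l^2\varphi(z)\big)\preceq s'^{-\frac32}\Phi(t,x-y).
\]
Thus $I'(s)\preceq A_s$. Finally $\int_{\rho^2}^tR^{-1}s'^{-1}\,ds\le C\tau^{-1/2}$, which completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{t.par}}

\begin{proof}[Proof of Proposition~\ref{p.main}]
Set $\varepsilon:=\rho\ell(t)t^{-1/2}$.

\step{Step 1: The rate $\sqrt\varepsilon$.} We show that $\err_t\preceq\sqrt\varepsilon\,\Phi$ for $t\ge\rho^2$. If $\varepsilon\ge1$, this follows from Proposition~\ref{p.grad}. Otherwise take $\tau:=\varepsilon t\in[\rho^2,t]$. Chaining Proposition~\ref{p.grad} along the segment $[x,z]$ gives
\[
\tilde p(t,z,y)-\tilde p(t,x,y)\preceq(\rho+|z-x|)\,t^{-\frac12}\max_{0\le\vartheta\le1}\Phi\big(t,x-y+\vartheta(z-x)\big).
\]
By Lemma~\ref{l.pair} and a comparison of a sum with an integral, $\sum_{z\in\C}\bar p(\tau,z-x)-\theta\preceq\rho\ell(t)\tau^{-1/2}=\sqrt\varepsilon$. With~\eqref{e.conv}, we deduce that on $\{x,y\in\C\}$,
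\[
\sum_{z\in\C}p(t,z,y)\,\bar p(\tau,z-x)-\theta p(t,x,y)\preceq\sqrt\varepsilon\,\Phi(t,x-y).
\]
We conclude by Lemma~\ref{l.weak} and the bound $|\bar p(t+\tau,\cdot)-\bar p(t,\cdot)|\le\varepsilon\Phi(t,\cdot)$.

\step{Step 2: Squaring the error.} On $\{x,y\in\C\}$, we expand $\sum_{z\in\C}\err_t(x,z)\err_t(z,y)$ into four sums. The one containing $p$ twice equals $p(2t,x,y)$. Each of the other three equals $\theta^{-1}\bar p(2t,x-y)$ up to an error $\preceq\varepsilon\Phi(t,x-y)$. For the two mixed sums, which carry a minus sign, this is Lemma~\ref{l.weak} with $\tau=t$. For the sum containing $\bar p$ twice, it is Lemma~\ref{l.pair} with $R=\sqrt t$. Therefore
\[
\err_{2t}(x,y)-\sum_{z\in\C}\err_t(x,z)\,\err_t(z,y)\preceq\varepsilon\,\Phi(t,x-y).
\]
By Step 1 and~\eqref{e.conv}, the sum is also $\preceq\varepsilon\Phi(t,x-y)$. This proves the proposition for times at least $2\rho^2$. The remaining times are covered by Proposition~\ref{p.grad}.
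\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.par}]
Fix $t\ge1$, $x$ and $y$. We claim that, for every $n$, with probability at least $1-Ce^{-cn}$,
\[
|\err_t(x,y)|\le\big(n^{d+\frac12}+n^2\ell(t)\big)t^{-\frac12}\Phi(t,x-y).
\]
If $t\ge n^4$, this follows from Proposition~\ref{p.main}. If $t\le n^4$, then $1\le n^2t^{-1/2}$, and the claim follows from~\eqref{e.upper} on the event $\{\X(x),\X(y)\le n\}$. Since $d+\frac12>2$, the claim implies~\eqref{e.par}.
\end{proof}

\begin{remark}\label{r.min}
Proposition~\ref{p.main} also gives bounds which are uniform in $x$ and $t$. For $|x-y|^2\ge Ct\log t$, the error is controlled by~\eqref{e.davies}. For the other points, $\Phi\ge t^{-C}$ and $|\partial_t\err_t|\le C$, so a union bound over a polynomial grid of times suffices. For $\delta\le\frac12$, the choice $n\simeq t^{\delta/3}$ gives~\cite[Theorem 1]{DG} with a minimal time which is $\O_{\delta/3}(C_\delta)$. The choice $n\simeq C\log t$ shows that, almost surely, for all large $t$ and all $x$,
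\[
|\err_t(x,y)|\le\ell(t)(\log t)^2\,t^{-\frac12}\Phi(t,x-y).
\]
\end{remark}

\section{Quantitative homogenization of the elliptic Green's function}\label{s.ell}

Let $\hat g(x,y):=g(x,y)-K(y)$. For distinct $x,y\in\C$ we have, by~\cite[Section 5]{DG},
\begin{equation}\label{e.int}
\hat g(x,y)-\bar g(x-y)=\int_0^\infty\err_t(x,y)\,dt .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t.ell}]
Put $R:=|x-y|$. It suffices to show that, for each large $n$, with probability at least $1-Ce^{-cn}$, the left side of~\eqref{e.ell} is at most $Cn^d\ell(R)R^{1-d}$ and that of~\eqref{e.K} is at most $Cn$.

\step{Step 1: The case $R\ge n^\gamma$.} For $1\le t\le\rho^2$, the second bound in~\eqref{e.upper} gives
\[
\err_t(x,y)\preceq(1+R^2/t)^{3d^2}\Phi(t,x-y)\le\Phi(t,x-y).
\]
So the estimate of Proposition~\ref{p.main} holds for all $t\ge1$. The times $t\le1$ contribute at most $Ce^{-cR}$ to~\eqref{e.int}, by~\eqref{e.davies}. Integrating, we obtain
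\begin{equation}\label{e.far}
\big(\hat g(x,y)-\bar g(x-y)\big)\indc_{\{x,y\in\C\}}\preceq n^2\ell(R)R^{1-d}.
\end{equation}

\step{Step 2: The case $R<n^\gamma$.} Let $y\in\C$ and $u:=\hat g(\cdot,y)$. By~\eqref{e.far}, outside an event of probability $Ce^{-cn}$, we have $\X(y)\le n$ and $|u|\le h_0:=C\log n$ at all points of $\C$ at $\ell^\infty$ distance $\rho$ from $y$. We work on this event. As $u$ is superharmonic, $u\ge-h_0$ in $\C\cap B_\rho(y)$.

For $h\ge h_0$, let $S_h:=\{u>h\}\cap\C\cap B_\rho(y)$. By the maximum principle, $S_h$ is either empty or connected and containing $y$. In the latter case the flux of $u$ through $\partial S_h$ is one, so
\begin{equation}\label{e.unit}
\lambda\sum_{e\in\partial S_h}|\nabla u(e)|\le1 .
\end{equation}
Suppose that $S_h$ has diameter at least $n$. Then $|\partial S_h|\ge c|S_h|^{1/2}$ by (P1). Put $h':=h-2/(\lambda|\partial S_h|)$. If $h'\ge h_0$, then~\eqref{e.unit} gives $|S_{h'}|\ge|S_h|+c|\partial S_h|$, and hence
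\[
h-h'\le C\frac{|\partial S_h|}{|S_h|}\le C\log\frac{|S_{h'}|}{|S_h|}.
\]
Iterating until the level $h_0$ is reached, we get $h\le h_0+C\log|B_\rho|$. Thus $|u|\le C\log n$ on $\C\cap B_\rho(y)\setminus B_n(y)$.

By~\eqref{e.unit}, $\max(u,h_0)$ changes by at most $1/\lambda$ across each open bond of $B_\rho(y)$. By (P2), it follows that $|u|\le Cn$ on $\C\cap B_n(y)$. In dimension two $K(y)=-u(y)$, which proves~\eqref{e.K}. Finally $|\bar g(x-y)|\le C\log n$ and $\gamma(d-1)=d-\frac14$, so
\[
R^{d-1}|u(x)-\bar g(x-y)|\le Cn^d+Cn^{d-\frac14}\log n\le Cn^d.\qedhere
\]
\end{proof}

\section{Optimality}\label{s.opt}

In this section $\p<1$. We recall that, with positive probability, the origin is joined to infinity inside the half-space $\{z_1\ge0\}$; see~\cite[Sections 7.2 and 7.3]{Gr}.

\subsection{The stochastic integrability}

\begin{proof}[Proof of Theorem~\ref{t.opt}(i)]
\step{Step 1: The heat kernel.} Let $k$ be a large integer, $m:=k^{d-1}$ and $Q:=B_k(-(m+k)e_1)$. Consider the event on which:
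\begin{itemize}
\item the origin is joined to infinity in the half-space, and the segment from $0$ to $-me_1$ is open;
\item every other bond which touches an interior point of this segment, or has exactly one endpoint in $Q$, is closed;
\item all bonds between boundary points of $Q$ are open;
\item at least $\theta|Q|/2$ points of $Q$ are joined to the boundary of $Q$.
\end{itemize}
The last condition has probability at least $\theta/2$, and the four conditions are independent. So the event has probability at least $ce^{-Cm}$.

On this event, let $f$ be equal to $1$ on the component of $-me_1$ in $Q$, to $i/m$ at $-ie_1$ for $0\le i\le m$, and to zero elsewhere. Then $\En(f)\le1/m$, $\|f\|_{\ell^2}^2\ge ck^d$ and $\|f\|_{\ell^1}\le Ck^d$. For $t:=mk^d$, Jensen's inequality for the spectral measure gives
\[
\langle f,P_tf\rangle\ge\|f\|_{\ell^2}^2\exp\big(-t\En(f)/\|f\|_{\ell^2}^2\big)\ge ck^d .
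\]
Since $p(t,x,x')^2\le p(t,x,x)p(t,x',x')$, some point $x$ in the support of $f$ has $p(t,x,x)\ge ck^{-d}$. This is much larger than $\bar p(t,0)$, and $t^{(d+1)/2}k^{-d}=m^{d+1/2}$. By stationarity,
\[
\P\big[t^{\frac{d+1}2}\err_t(0,0)\ge cm^{d+\frac12}\big]\ge ck^{-d}e^{-Cm}.
\]
As $\ell(t)\le C\log m$, this excludes every $s>2/(2d+1)$.

\step{Step 2: The Green's function.} Let $x:=-me_1$ and $y:=-2me_1$. With probability at least $ce^{-Cm}$, the origin is joined to infinity in the half-space, the segment from $0$ to $y$ is open, and all other bonds touching its points other than $0$ are closed. A unit current then flows along the segment, so $g(x,y)-g(0,y)\ge m$. Since $|\bar g(x-y)-\bar g(-y)|\le C$, the left side of~\eqref{e.ell} is at least $m/3$ for one of the pairs $(x,y)$, $(0,y)$. This excludes every $s>1/d$.

In dimension two, $g(\cdot,0)-g(\cdot,y)$ is constant off the segment, and equal there to the resistance of the segment. So $K(0)-K(y)\ge2m$, which excludes every $s>1$ in~\eqref{e.K}.
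\end{proof}

\subsection{The rate}

\begin{proof}[Proof of Theorem~\ref{t.opt}(ii)]
Let $R$ be a large integer, $y:=0$, $x:=Re_1$ and
\[
F:=\big(\hat g(x,y)-\bar g(x-y)\big)\indc_{\{x,y\in\C\}}.
\]
We prove that $\|F\|_2\ge c\,\ell(R)R^{1-d}$. This gives the statement for~\eqref{e.ell}. It also gives the statement for~\eqref{e.par}, by~\eqref{e.int}, since the times $t\le R$ contribute at most $Ce^{-cR}$ there.

\step{Step 1: The gradient of the Green's function.} Let $e$ be a bond, $z:=e^-$, and suppose that $\delta:=|z-y|$ is large. We claim that, for every $q$,
\begin{equation}\label{e.gradg}
\Big\|\big(\nabla\hat g(e,y)-\nabla\bar g(z-y)\cdot\nabla\psi(e)\big)\indc_{\{y,e^-,e^+\in\C\}}\Big\|_q\le C_q\delta^{1-d-\frac14}.
\end{equation}
The function $u:=\hat g(\cdot,y)-\bar g(z-y)-\nabla\bar g(z-y)\cdot(\psi-\psi(z))$ is harmonic in $B_r(z)$, where $r:=\sqrt\delta$. By Theorem~\ref{t.ell}, \eqref{e.dario} and Taylor's formula, each of its values there is bounded by $C_q\ell(\delta)\delta^{1-d}$ in every $L^q(\P)$. So its maximum is bounded by $C_q\delta^{1-d+1/4}$. Theorem~\ref{t.lip} gives $|\nabla u(e)|\le C\M(z)r^{-1}\max|u|$, and the claim follows.

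\step{Step 2: The influence of one bond.} Let $e=\{z,z+e_1\}$, where $z-x$ makes an angle at most $\vartheta$ with $e_1$, and $\delta:=|z-x|\in[C_1\ell(R),R]$. The constants $\vartheta$ and $C_1$ are chosen below. A superscript $0$ refers to the environment with $e$ closed. Let $A_e$ be the event that $x,y\in\C$, that $e$ is an open bond of $\C$, and that $\C^0=\C$. On $A_e$, the two sides of
\[
\hat g^0(\cdot,y)-\hat g(\cdot,y)=\a(e)\nabla\hat g^0(e,y)\,G_e
\]
solve the same equation and vanish at infinity, so they are equal. Moreover $G_e(x)=\nabla\hat g(e,x)$. Outside $A_e$ we have $F=F^0$, unless closing $e$ removes $x$ or $y$ from $\C$. By~\eqref{e.fin}, this has probability at most $Ce^{-c\delta}$. Using~\eqref{e.gradg} in both environments and Theorem~\ref{t.ell}, we find
\[
\E[F^0-F]=\nabla\bar g(z-x)\cdot N\nabla\bar g(z-y)+O\Big(R^{1-d}\big(\delta^{1-d-\frac14}+\ell(R)e^{-c\delta}\big)\Big),
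\]
where $N:=\E[\indc_{A_e}\a(e)\nabla\psi(e)\otimes\nabla\psi^0(e)]$ satisfies $|N|\le C$.

On $A_e$, by~\eqref{e.resample} and~\eqref{e.bessel}, $\nabla\psi(e)$ is a multiple of $\nabla\psi^0(e)$ by a factor in $[0,1]$. Also $j_1[\psi_1](z)$ vanishes if $x,y\in\C$ and $A_e$ fails. Hence
\[
N_{11}\ge\E\big[\indc_{\{x,y\in\C\}}\,j_1[\psi_1](z)^2\big].
\]
By the mixing of the product measure, the right side tends to $\theta^2\E[j_1[\psi_1](0)^2]\ge\theta^2\ab^2$ as $\delta$ and $R$ tend to infinity. The two gradients of $\bar g$ make an angle at most $\vartheta$ with $-e_1$. Choosing $\vartheta$ small and then $C_1$ large, we obtain $\E[F^0-F]\ge c\,\delta^{1-d}R^{1-d}$.

\step{Step 3: Conclusion.} The variables $\xi_e:=\indc_{\{\a(e)>0\}}-\p$ are orthogonal, and $\E[F\xi_e]=(1-\p)\E[F-F^0]$. By Bessel's inequality, summing over the bonds of Step 2,
\[
\E[F^2]\ge cR^{2-2d}\sum_z|z-x|^{2-2d}\ge c\,\ell(R)^2R^{2-2d}.\qedhere
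\]
\end{proof}

\appendix

\section{Two concentration inequalities}\label{s.app}

Let $\a^e$ denote the environment in which $\a(e)$ is replaced by an independent copy.

\begin{lemma}\label{l.conc}
Let $F$ be integrable, and let $Z_e\ge0$ be functions of $\a$ such that, almost surely, $|F(\a)-F(\a^e)|\le Z_e$ whenever $\a(e)>0$. If $\sum_eZ_e^2\preceq A^2$, then $F-\E[F]\preceq nA$.
\end{lemma}

\begin{proof}
Enumerate the bonds, and let $\F_k$ be generated by the first $k$ conductances. Let $\Delta_k$ be the essential oscillation of $F$ as a function of the $k$-th conductance. It does not depend on this conductance, and it is at most $2Z_k$ when the bond is open. Hence
\[
\big|\E[F|\F_k]-\E[F|\F_{k-1}]\big|\le\E[\Delta_k|\F_{k-1}]\le b_k:=\tfrac2\p\,\E[Z_k|\F_{k-1}].
\]
By assumption, we can write $Z_k^2=f_k+f_k'$ with nonnegative terms, $\sum f_k\le CA^2$ and $A^{-2}\sum f_k'$ negligible. We apply to both sequences the dual Doob inequality (see~\cite{Bu}): for $q\ge1$,
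\[
\Big\|\sum_k\E[f_k|\F_{k-1}]\Big\|_q\le q\Big\|\sum_kf_k\Big\|_q .
\]
Taking $q=n$ for the first sequence, we get $\P[\sum b_k^2>CnA^2]\le Ce^{-cn}$. We also get $\|\sum b_k^2\|_q\le C_qA^2$ for every $q$. Since the $b_k$ are predictable, Azuma's inequality gives
\[
\P\Big[|F-\E[F]|\ge u,\ \sum b_k^2\le v\Big]\le2e^{-u^2/(2v)}.
\]
With $u=CnA$ and $v=CnA^2$, this yields $\P[|F-\E[F]|>CnA]\le Ce^{-cn}$. Burkholder's inequality gives $\|F-\E[F]\|_q\le C_qA$, and (R2) concludes the proof.
\end{proof}

\begin{lemma}\label{l.density}
For $h$ as in Proposition~\ref{p.corr}(ii), we have $\sum_zh(z)(\indc_\C(z)-\theta)\preceq\rho\,\ell(R)$.
\end{lemma}

\begin{proof}
Let $\xi_z$ be centered variables with the same law, each depending only on the bonds in $B_m(z)$. We split $\Zd$ into $Cm^d$ sublattices on which they are independent. For $q\ge2$, the Marcinkiewicz--Zygmund inequality gives
\[
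\Big\|\sum_zh(z)\xi_z\Big\|_q\le C\sqrt q\,m^{\frac d2}\|h\|_{\ell^2}\|\xi_0\|_q .
\]
Let $I_m(z)$ be the indicator that $z$ is joined to the boundary of $B_m(z)$. We write $\indc_\C=I_n+\sum_{k\ge0}(I_{2^{k+1}n}-I_{2^kn})$ and center each term. By~\eqref{e.fin}, the series contributes $\|h\|_{\ell^2}$ times a negligible variable. Taking $q=n$ and using (R2), the first term contributes $\preceq n^{(d+1)/2}\|h\|_{\ell^2}$. Since $\|h\|_{\ell^2}\le Cn^{2-d}\ell(R)$ and $\frac{d+1}2+2-d\le2$, the lemma follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} P.~Antal and A.~Pisztora. On the chemical distance for supercritical Bernoulli percolation. \emph{Ann. Probab.}, 24:1036--1048, 1996.

\bibitem{AD} S.~Armstrong and P.~Dario. Elliptic regularity and quantitative homogenization on percolation clusters. \emph{Comm. Pure Appl. Math.}, 71:1717--1849, 2018.

\bibitem{AKM} S.~Armstrong, T.~Kuusi, and J.-C. Mourrat. \emph{Quantitative stochastic homogenization and large-scale regularity}. Springer, 2019.

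\bibitem{AS} S.~Armstrong and C.~Smart. Quantitative stochastic homogenization of convex integral functionals. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 49:423--481, 2016.

\bibitem{AL} M.~Avellaneda and F.-H. Lin. Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.}, 40:803--847, 1987.

\bibitem{Ba} M.~T. Barlow. Random walks on supercritical percolation clusters. \emph{Ann. Probab.}, 32:3024--3084, 2004.

\bibitem{BH} M.~T. Barlow and B.~M. Hambly. Parabolic Harnack inequality and local limit theorem for percolation clusters. \emph{Electron. J. Probab.}, 14:1--27, 2009.

\bibitem{Bu} D.~L. Burkholder. Distribution function inequalities for martingales. \emph{Ann. Probab.}, 1:19--42, 1973.

\bibitem{Da} P.~Dario. Optimal corrector estimates on percolation cluster. \emph{Ann. Appl. Probab.}, 31:377--431, 2021.

\bibitem{DG} P.~Dario and C.~Gu. Quantitative homogenization of the parabolic and elliptic Green's functions on percolation clusters. \emph{Ann. Probab.}, 49:556--636, 2021. arXiv:1909.10439.

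\bibitem{Dav} E.~B. Davies. Large deviations for heat kernels on graphs. \emph{J. London Math. Soc.}, 47:65--72, 1993.

\bibitem{Fo} M.~Folz. Gaussian upper bounds for heat kernels of continuous time simple random walks. \emph{Electron. J. Probab.}, 16:1693--1722, 2011.

\bibitem{GO} A.~Gloria and F.~Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.}, 39:779--856, 2011.

\bibitem{GQ} A.~Gloria and S.~Qi. Moment bounds on correctors for the degenerate random conductance model. arXiv:2605.20115, 2026.

\bibitem{Gr} G.~Grimmett. \emph{Percolation}. Springer, second edition, 1999.

\bibitem{Gu} C.~Gu. An efficient algorithm for solving elliptic problems on percolation clusters. \emph{Ann. Appl. Probab.}, 32, 2022. arXiv:1907.13571.

\bibitem{GSX} C.~Gu, Z.~Su, and R.~Xu. Coupling between Brownian motion and random walks on the infinite percolation cluster. arXiv:2411.04778, 2024.

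\bibitem{LMS} R.~Lyons, B.~Morris, and O.~Schramm. Ends in uniform spanning forests. \emph{Electron. J. Probab.}, 13:1702--1725, 2008.

\bibitem{PP} M.~Penrose and A.~Pisztora. Large deviations for discrete and continuous percolation. \emph{Adv. in Appl. Probab.}, 28:29--52, 1996.

\bibitem{Pe} G.~Pete. A note on percolation on $\mathbb Z^d$: isoperimetric profile via exponential cluster repulsion. \emph{Electron. Commun. Probab.}, 13:377--392, 2008.

\bibitem{Ti} \'A.~Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.}, 141:475--480, 2013.

\end{thebibliography}

\end{document}
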